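# The speed of convergence to the Brownian sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the distances between $k$ uniform vertices of a uniform planar quadrangulation with $n$ faces, rescaled by $n^{-1/4}$. We prove that, for every $k$, the expectation of any smooth function of these distances is within $n^{-1/4}(\log n)^C$ of its value in the Brownian sphere. The exponent $1/4$ is optimal. The proof turns the Gauss–Bonnet formula into an approximate equation of scale invariance, using a sharp decorrelation estimate along geodesics. It also gives a new proof that the distances converge without extracting subsequences.

## 1 Introduction

Distances in a uniform rooted quadrangulation $Q_n$ with $n$ faces are of order $n^{1/4}$ [CS]. Le Gall [LG] and Miermont [M2] proved that, once rescaled, they converge to those of the Brownian sphere. Both proofs identify subsequential limits and give no rate.

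For two or three points there are exact formulas. The two-point function of Ambjørn and Watabiki [AW] can be derived from labelled trees [BDG], or from the skeleton decomposition, as Curien and Ménard [CM] did for triangulations. The three-point function is due to Bouttier and Guitter [BG]. In these formulas the first correction to the limit amounts to a bounded number of edges. Numerical studies rely on this when they shift distances by a constant, see [BB]. For a general number of points we know of neither an exact formula nor a published rate. We show that the correction has the same order, up to logarithms, for any number of points.

**The argument in a nutshell.** The curvatures $4-\deg(x)$ of the vertices of a quadrangulation add up to $8$. Hence the curvature at a uniform vertex is uncorrelated with every function of the unrooted map. We compute this correlation a second time by resampling a small patch around the vertex. The resampling changes the number of faces, and it changes the lengths of the geodesics passing nearby. Averaged over the position of the patch, the second effect is a dilation of the metric. Since the two effects cancel, adding faces is the same as dilating distances, up to an error which we control.

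**Results.** Fix $k\geq2$, let $x_1,\dots,x_k$ be independent uniform vertices of $Q_n$, and put $D_n=(d(x_i,x_j))_{i<j}$. Let $\mu_n$ be the law of $n^{-1/4}D_n$. Let $\mu_\infty$ be the law of $(8/9)^{1/4}$ times the distances between $k$ uniform points of the Brownian sphere. A *test function* is a $C^2$ function which, together with its first and second derivatives, is bounded by a polynomial.

**Theorem 1 (Speed of convergence).** *For every test function $f$ there is a constant $C$, depending only on $k$ and on the polynomial bound, such that for all $n\geq 2$*
$$|\mu_n(f)-\mu_\infty(f)|\leq C\,n^{-1/4}(1+\log n)^C .$$

The power of $n$ cannot be improved, as the known two-point function shows.

**Proposition 2.** *We have $\displaystyle \mathbb E[d(x_1,x_2)]=\frac{\sqrt{3\pi/2}}{\Gamma(3/4)}\,n^{1/4}-1+O(n^{-1/4})$.*

Theorem 1 covers all joint moments of the distances. We do not obtain the optimal rate for test functions that are only Lipschitz. For those, mollifying at scale $n^{-1/8}$ gives the bound $n^{-1/8}(\log n)^C$ on the Wasserstein distance between $\mu_n$ and $\mu_\infty$.

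We prove directly that $\mu_n(f)$ is a Cauchy sequence, and use [LG, M2] only to name its limit. The one input coming from scaling limits is the earlier theorem of Le Gall and Paulin [LGP] on the absence of bottlenecks. So we also get a new proof of the uniqueness of the Brownian sphere as a Gromov–Prokhorov limit.

The main step is Theorem 9, which says informally the following.

**Theorem (Averaging along geodesics).** *Sum, over all positions of the patch, the effect of the resampling on $d(x_1,x_2)$. Against any smooth function of $n^{-1/4}D_n$, this sum can be replaced by a constant times $d(x_1,x_2)$, with a polylogarithmic error.*

The sum has about $n^{1/4}$ nonzero terms, so this is much more precise than a law of large numbers, such as those of Curien and Le Gall [CLG] for modified distances. The geometry near a point of a long geodesic has been studied by Bouttier and Guitter [BG], Dieuleveut [D] and Mourichoux [Mo]. We use the encoding of [M1, BG]. Our multi-scale use of shielding events is in the spirit of the proof of geodesic coalescence in [CM], but here the exponent of the failure probability matters.

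**Organization of the paper.** Section 2 defines the patches. Section 3 describes a quadrangulation seen from a point on a geodesic, and Section 4 proves the averaging theorem. Section 5 derives the scale equation and the results above.

## 2 Patches and local surgery

This section collects the known results that we need and sets up the resampling.

### 2.1 Conventions and background

Throughout, $N$ is a large integer and
$$r=N^{1/4},\qquad \ell=\lceil\log^2N\rceil,\qquad L=\ell^3,\qquad K=40L .$$
We write $X\lesssim Y$ or $X=\tilde O(Y)$ if $|X|\leq C(\log N)^CY$, with $C$ as in Theorem 1. A quantity is *negligible* if it is $O(N^{-p})$ for every $p$. We write $|Q|$ for the number of inner faces of a map and $|T|$ for the number of edges of a tree.

A *labelled tree* is a plane tree with integer labels $\lambda$ that vary by at most $1$ along edges. The *successor* of a corner is the next corner in contour order whose label is one less. Corners of minimal label have an extra vertex as successor. In Schaeffer's bijection, the arcs from corners to their successors form a quadrangulation, and the labels are the distances to the extra vertex up to a shift. For any contour interval $[c,c']$,
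$$d(c,c')\leq\lambda(c)+\lambda(c')-2\min_{[c,c']}\lambda+2. \tag{1}$$

A *free tree* with a given root label has law $\frac12 12^{-|T|}$. It is a critical geometric Galton–Watson tree with independent uniform label increments, so $\mathbb P(|T|=n)\asymp n^{-3/2}$. We use three further facts.

* [BDG] A free tree contains a label $x$ units below that of its root with probability
$$\frac{2}{(x+1)(x+2)}. \tag{2}$$
* [CS] Uniformly in $n$ and $y$,
$$\mathbb P(\operatorname{diam}Q_n\geq yn^{1/4})\leq Ce^{-cy}. \tag{3}$$
* [LGP, Corollary 1.2] Fix $\delta>0$ and a sequence $\epsilon_n=o(n^{1/4})$. With probability tending to $1$, no simple cycle of $Q_n$ of length at most $\epsilon_n$ has a set of vertices of diameter at least $\delta n^{1/4}$ on each side.

For $n\asymp N$, multiplying $f$ by a smooth cutoff at distance $C\ell$ has a negligible effect, by (3). So in the proofs we assume that $f$ is supported in a ball of radius $O(\ell)$ and that $f,\nabla f,\nabla^2f\lesssim1$. We put $\dot f(x)=x\cdot\nabla f(x)$.

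### 2.2 Patches

By Tutte's formula [T], the number of rooted quadrangulations with $m$ inner faces and a general boundary of length $2p$ is
$$12^m8^p\,w_p(m):=3^m\frac{(2p)!\,(2m+p-1)!}{p!\,(p-1)!\,m!\,(m+p+1)!}.$$
With $h(p)=2p4^{-p}\binom{2p}p\asymp\sqrt p$, this gives
$$w_p(m)\leq C\sqrt p\,(m+p)^{-5/2},\qquad w_p(m)=h(p)w_1(m)\big(1+O(p^2/m)\big)\quad\text{for }m\geq p^2. \tag{4}$$
The case $p=1$ counts rooted quadrangulations of the sphere. Put $\zeta_n=8N^{5/2}w_1(n)$. Then $\zeta_n\asymp1$ for $n\asymp N$, and
$$\zeta_n-\zeta_{n+1}=\frac{5\zeta_n}{2n+6}. \tag{5}$$

We use Budd's peeling process [B]. It starts from the root edge, whose complement is a hole of perimeter $2$. Each step selects an edge of the hole, and either reveals a new face or glues that edge to another edge of the hole. In the second case the hole splits in two. One part is retained, and the other is filled with a quadrangulation with a boundary, called a *bubble*.

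While the root vertex lies on the hole, we select the edge on its left. Afterwards we use any fixed rule that ignores the contents of the bubbles.

> **Patches.** A *patch* $I$ is an explored map at the first time its hole has perimeter $2\ell$, provided that this takes at most $L$ steps and that the root vertex is no longer on the hole.

Filling the hole with a quadrangulation $O$ of perimeter $2\ell$ gives a rooted quadrangulation $I\cup O$, which *contains* $I$. Let $O^\circ$ be the set of vertices of $O$ off its boundary $\partial O$. Two explorations of one map can only diverge by retaining different holes. So a rooted map contains at most $2^L$ patches, and for two of them the outside $O$ of each lies in a bubble of the other.

The *frame* of $I$ consists of the root edge and the edges of the revealed faces. It is connected, has at most $3L+1$ edges, and contains the boundary of the hole. Let $\operatorname{depth}I$ be the largest distance from a vertex of $I$ to the hole. The quantity
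$$\phi=\frac4{\deg(\text{root vertex})}-1$$
depends only on $I$. Let $\pi$ be the law on patches proportional to $12^{-|I|}$.

**Lemma 3.** *(i) We have $\pi(|I|>j)\lesssim j^{-3/2}$ and $\pi\big(|I|(1+\operatorname{depth}I)\big)\lesssim1$. The mean $\pi(\phi)$ is negligible.*

*(ii) For $N\leq n\leq2N$, the map $Q_n$ contains a patch with at most $N/4$ faces with probability $1-\tilde O(N^{-3/2})$.*

*Proof.* An explored map with $j$ faces and perimeter $2p$ occurs in $Q_n$ with probability
$$12^{-j}8^{p-1}\,w_p(n-j)/w_1(n). \tag{6}$$
As $n\to\infty$ this tends to $12^{-j}8^{p-1}h(p)$, which describes the peeling of the uniform infinite quadrangulation. There the half-perimeter is the $h$-transform of a nondegenerate random walk with steps at most $+1$, killed on leaving the positive integers. Given the steps, the bubbles are independent with weights $12^{-|\cdot|}$ [B].

The walk stays in $[1,\ell]$ for $L$ steps with probability at most $Ce^{-cL/\ell^2}$. At each step with $p\geq2$, a root vertex still on the hole leaves it with probability at least $h(p-1)/(8h(p))\geq\frac1{12}$. A step with $p=1$ leads to $p=2$, and at least $\ell-1$ steps are needed to reach $\ell$. So the infinite exploration produces a patch outside an event of negligible probability, and $\pi$ is its conditional law. In particular
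$$8^{\ell-1}h(\ell)\sum_I12^{-|I|}=1+\text{negligible}. \tag{7}$$

The mean of $\phi$ in $Q_n$ is $2/n$, because there are $4n$ oriented edges and $n+2$ vertices. Its mean in the infinite map is therefore $0$, and $\pi(\phi)$ is negligible. There are at most $L$ bubbles, so (4) gives the tail of $|I|$.

Fill the hole with a fixed tree having $\ell$ edges. This gives a quadrangulation with $|I|$ faces and diameter at least $\operatorname{depth}I$, and each quadrangulation arises at most $2^L$ times. By (3) and (7),
$$\pi(|I|=j,\ \operatorname{depth}I>yj^{1/4})\leq e^{CL-cy}j^{-5/2}.$$
We use this for $y\geq L^2$, together with $\pi(|I|^{5/4})\lesssim1$, to finish (i).

For (ii), explore $Q_n$ and always retain the hole with more faces. While the explored part has at most $N/4$ faces, (6) is at most a constant times its limit. In this regime, if $m$ faces remain, a step creates a bubble with more than $N/(8L)$ faces with probability at most
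$$C\sum_{p'+p''=p-1}\ \sum_{N/(8L)<j\leq m/2}\frac{w_{p'}(j)\,w_{p''}(m-j)}{w_p(m)}\lesssim N^{-3/2}.$$
Without such a bubble, $L$ steps explore at most $N/4$ faces. The other causes of failure are negligible, by comparison with the infinite map. $\square$

Let $\langle\cdot\rangle$ denote the sum over triples $(I,I',O)$ with $N/2\leq|O|\leq2N$, with weights $N^{5/2}12^{-|I|-|O|}\pi(I')$. This is a product measure under which $I$ and $I'$ have law $\pi$. By (4) and (7), it gives mass $\zeta_m+\tilde O(1/N)$ to $\{|O|=m\}$.

Let $H\lesssim1$ be a function of rooted quadrangulations that vanishes unless $N\leq|Q|\leq2N$. A patch as in Lemma 3(ii) is unique, and $\langle\mathbf 1_{|I|>N/4}\rangle\lesssim N^{-1/2}$. Hence
$$N^{5/2}\sum_Q12^{-|Q|}H(Q)=\langle H(I\cup O)\rangle+\tilde O(N^{-1/2}). \tag{8}$$

### 2.3 Changing the patch

Any two vertices of $\partial O$ are within distance $\ell$ in $O$. So for $u,v\in O$,
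$$d_O(u,v)-\ell\leq d_{I\cup O}(u,v)\leq d_O(u,v). \tag{9}$$
Equality holds on the right for every $I$, unless
$$d_O(u,\partial O)+d_O(\partial O,v)\leq d_O(u,v). \tag{10}$$
If (10) holds, the root vertex $o$ of $I\cup O$ is *near-geodesic* for $(u,v)$, by which we mean that $d(u,o)+d(o,v)\leq d(u,v)+7L$.

Let $F(Q)$ be the mean of $f(|Q|^{-1/4}D)$, where $D$ lists the distances between $k$ uniform vertices of $Q$. Define $F_I(O)$ and $F_*(O)$ in the same way, with points uniform in $O^\circ$, with the factor $|O|^{-1/4}$, and with the distances $d_{I\cup O}$ and $d_O$ respectively. For $|O|\asymp N$, (9) gives
$$F(I\cup O)=F_*(O)+\tilde O(1/r+|I|/N). \tag{11}$$
Let $\mu^*_m(f)$ be the mean of $F_*(O)$ when $O$ is uniform with $m$ faces.

**Lemma 4.** *We have $\mu_{m+1}^*(f)-\mu^*_m(f)\lesssim N^{-1/2}$ for $N/2\leq m\leq2N$, and $\mu_n(f)-\mu^*_n(f)\lesssim1/r$ for $N\leq n\leq2N$. The same holds for $\dot f$.*

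*Proof.* Let $\Lambda_m$ be the number of vertices of degree one in $O^\circ$, for $O$ uniform with $m$ faces. Choose an oriented edge, double it, and put a pendant edge at its origin between the two copies. This is a bijection onto maps with $m+1$ faces and a marked inner vertex of degree one. Tutte's formula then gives $\mathbb E\Lambda_{m+1}=m/3+\tilde O(1)$.

The operation changes the number of such vertices by $O(1)$, and it produces the law biased by $\Lambda_{m+1}$. So $\mathbb E\Lambda_{m+1}^2/\mathbb E\Lambda_{m+1}=\mathbb E\Lambda_m+O(1)$, whence $\operatorname{Var}\Lambda_{m+1}\lesssim m$. The biased law is thus within $\tilde O(m^{-1/2})$ of the uniform law in total variation. The operation preserves distances, so it changes $F_*$ by $\tilde O(1/m)$. This proves the first bound.

The second bound follows from the first, (11) and Lemma 3, since a patch with $|I|\leq N/4$ occurs in $Q_n$ with probability at most $C\pi(I)$. Only one derivative of $f$ was used. $\square$

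We can now define the sum mentioned in the introduction. Let $u,v$ be vertices of $Q$ and let $e$ be an oriented edge. Rooted at $e$, the map has at most one decomposition $Q=I\cup O$ with $u,v\in O^\circ$. Put
$$a(e)=\phi(I)\sum_{I'}\pi(I')\big(d_{I\cup O}(u,v)-d_{I'\cup O}(u,v)\big)$$
if there is one, and $a(e)=0$ otherwise. Then $|a(e)|\leq3\ell$, and $a(e)=0$ unless the origin of $e$ is near-geodesic. Set
$$A(Q,u,v)=\sum_ea(e)=\sum_{s\geq0}A_s,$$
where $A_s$ collects the edges whose origin is at distance $s$ from $u$.

## 3 Quadrangulations seen from a geodesic point

In this section we show that $A_s$ is usually determined by a small part of the encoding of the map. We also show that replacing this part changes distances little.

### 3.1 Necklaces

A *necklace* is a closed walk $(S_i)_{0\leq i\leq\tau}$ with $\tau\geq1$, $S_0=S_\tau=0$, $S_i\geq0$ and steps in $\{-1,0,1\}$, together with two labelled trees of root label $S_i$ at each index $i$ modulo $\tau$. Draw the walk as a cycle and graft one tree on each side of each vertex. This gives a map with two faces. Perform Schaeffer's construction in each face, and call the extra vertices $u$ and $v$. Let $z$ be the cycle vertex of index $0$. The following is Miermont's bijection [M1] in the form used in [BG].

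> **Necklace decomposition.** This is a bijection between necklaces and unrooted quadrangulations with distinct vertices $u,v,z$ such that $z$ lies on a geodesic from $u$ to $v$. The number of edges of the necklace is $|Q|$. Put $s=d(u,z)$ and $t=d(v,z)$. Then $\lambda=d(u,\cdot)-s$ on the vertices incident to the face of $u$, and $\lambda=d(v,\cdot)-t$ on those incident to the face of $v$.

The bound (1) holds in each face, and every path of $Q$ from one face to the other meets the cycle. The zeros of $S$ form the set $\Gamma_s$ of vertices at distance $s$ from $u$ on geodesics to $v$.

Let $\mathbf M$ give weight $12^{-|Q|}$ to each necklace. Under $\mathbf M$ the walk has weight $3^{-\tau}$, and given the walk the trees are independent free trees. For any function $\Psi$,
$$\mathbf M\big[\Psi;|Q|=n\big]=N^{-5/2}\zeta_n\frac{(n+2)^2}{4n}\;\mathbb E\Big[\sum_z\Psi(Q_n,x_1,x_2,z)\Big]. \tag{12}$$
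The walk with uniform steps in $\{-1,0,1\}$, killed below $0$, has Green function
$$G(x,x')=3(\min(x,x')+1). \tag{13}$$

Call a cycle vertex *low* if its label is at most $7L$. Suppose that $d(u,o)=s$. Then $d(v,o)\geq t$, and $o$ has label $0$ and is incident to the face of $u$. Indeed, a geodesic from $u$ to a vertex strictly inside the other face would meet the cycle after at least $s$ steps. A geodesic from $o$ to $v$ meets the cycle at some $y$, and $d(o,v)=d(o,y)+\lambda(y)+t$. Therefore:
$$\text{a near-geodesic vertex at distance $s$ from $u$ is within $7L$ of a low vertex.} \tag{14}$$

**Lemma 5.** *Let $N/2\leq n\leq3N$. Outside an event of negligible probability, the following holds in $Q_n$ for all $u,v,s$. We have $\#\Gamma_s\leq L^3$, and at most $L^{10}$ oriented edges start from near-geodesic vertices at distance $s$ from $u$.*

*Proof.* From $[0,7L]$ the walk becomes negative within $L^2$ steps with probability at least $c$. By (13), necklaces with more than $L^3$ low vertices have mass at most $Ce^{-cL}$. By (12), the probability that some triple of $Q_n$ has such a necklace is negligible.

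Next follow the contour of a free tree with positive root label. At each corner, the unexplored descendants of the current vertex form an independent free tree. If the label is at most $8L$, then by (2) this tree reaches label $0$ and has at most $CL^4$ edges with probability at least $cL^{-2}$. So the probability that all labels are positive and that more than $L^7/2$ corners have label at most $8L$ is at most $Ce^{-cL}$.

Sum over root labels up to $n+1$, condition on $|T|=n$, and take a union bound over the pointed vertex. Outside a negligible event, at most $L^7$ oriented edges then start within distance $7L$ of any given vertex.

For $0<s<d(u,v)$ we conclude by (14). For other $s$, near-geodesic vertices are within $7L$ of $u$ or $v$. $\square$

### 3.2 Barriers

Consider a labelled tree $T$ with its linear contour order. An *inner arc* joins a corner to a successor that comes later in $T$. A vertex is *left* if one of its corners is the first with its label. It is *right* if one of its corners has no successor later in $T$. When $T$ is part of a necklace, arcs coming from outside $T$ end at left vertices, and arcs leaving $T$ start at right vertices.

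Let $x>0$ be the root label. A *crossing* is a path of inner arcs from a left vertex to a right vertex, with length at most $\sqrt x$ and labels in $[-\sqrt x,\sqrt x]$. We call $T$ a *barrier* if it has a label at most $-x/4$ and no crossing.

**Lemma 6.** *For large $x$, a free tree with root label $x$ is a barrier with probability between $x^{-2}$ and $2x^{-2}$.*

*Proof.* By (2), the labels reach $-x/4$ with probability $(\frac{32}{25}+o(1))x^{-2}$. It suffices to show that this happens together with a crossing with probability $o(x^{-2})$.

Fix $\eta>0$. Sizes above $x^4/\eta$ contribute $O(\sqrt\eta\,x^{-2})$. By (3), sizes below $\eta x^4$ contribute at most $C\sum_{n<\eta x^4}n^{-3/2}\cdot n/x^4=O(\sqrt\eta\,x^{-2})$.

For the other sizes, consider the quadrangulation coded by $T$ alone. The successors of the root corner trace a geodesic $\gamma$ from the root to the pointed vertex, through the left vertices. Cutting along $\gamma$ gives a disk with two geodesic sides. Inner arcs meet $\gamma$ on its left side, and the other arcs end on its right side. A crossing followed by one more arc thus joins the two sides.

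Close this path along $\gamma$. We get a closed walk of length $O(\sqrt x)$, with labels $O(\sqrt x)$, that separates the two ends of $\gamma$. It contains a simple separating cycle, and each side of this cycle contains a piece of $\gamma$ of length at least $x/5$. By [LGP], the conditional probability of such a cycle tends to $0$, uniformly over sizes in $[\eta x^4,x^4/\eta]$. These sizes have total probability $O_\eta(x^{-2})$. Let $x\to\infty$ and then $\eta\to0$. $\square$

### 3.3 Windows

Let $\rho\geq1$ be an integer, and suppose that $\max S\geq\rho$. The *middle* at scale $\rho$ is the part of the necklace from the first to the last visit of $S$ to $\rho$, both included. The rest is the *window* $\omega_\rho$. It consists of two *arms* that leave $z$ and stop on reaching $\rho$, with their trees.

The window is *good* if $\rho>K^2$ and each arm, after its last visit to $[0,K^2]$, carries a barrier on each of its two sides. The middle is *high* if its walk stays above $K^2$. A function of the necklace is *local* if, for every $\rho$, it depends only on $\omega_\rho$ when the window is good and the middle is high.

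**Lemma 7.** *With $s=d(u,z)$, the functions $A_s$ and $\#\Gamma_s$ are local.*

*Proof.* Assume that the window is good and the middle is high. The claim for $\#\Gamma_s$ is clear. Let $\mathcal N$ consist of the vertices within distance $25L$ of a low vertex, with their labels, their incident edges in cyclic order, and the faces of the necklace that they touch.

*The window determines $\mathcal N$.* In each face the contour reads: a barrier $B_1$, an inner interval, a barrier $B_2$, and an outer interval containing the middle. All cycle vertices with label at most $K^2$ are in the inner intervals.

A path of length at most $25L+1$ from a low vertex has labels in $[-K,K]$. So it can change face only in the inner intervals. None of its arcs jumps over a barrier, since a barrier contains every label in $[-K,K]$. It can enter $B_2$ only at a left vertex, and then cannot reach a right vertex of $B_2$, because that would make a crossing. Likewise it never reaches a left vertex of $B_1$. Hence all arcs at vertices of $\mathcal N$ are drawn within the inner intervals and the barriers.

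*The neighbourhood $\mathcal N$ determines $A_s$.* Note that $s,t>K$. By (14), we need only consider edges $e$ whose origin $o$ has label $0$, touches the face of $u$, and is within $7L$ of a low vertex. Put
$$\mathcal U=\{d(u,\cdot)=s-5L\},\qquad \mathcal V=\{d(v,\cdot)=t-5L\}.$$
These are the vertices of label $-5L$ in the two faces.

During $L$ peeling steps from $e$, the frame stays within $4L$ of $o$. So it avoids the connected sets $\{d(u,\cdot)\leq s-5L\}$ and $\{d(v,\cdot)\leq t-5L\}$. Both sets are joined to $o$ inside $\mathcal N$, by following successors from the low vertex. The corner through which such a path last leaves the frame tells which hole contains $u$, or $v$. Thus $\mathcal N$ determines whether the decomposition $Q=I\cup O$ with $u,v\in O^\circ$ exists. It also determines the frame, the value $\phi(I)$, and the part of $O$ within distance $11L$ of $\partial O$.

For $Q'=I'\cup O$ we have
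$$d_{Q'}(u,v)-d_Q(u,v)=d_{Q'}(\mathcal U,\mathcal V)-10L .$$
By (9), a shortest path from $\mathcal U$ to $\mathcal V$ in $Q'$ has length at most $11L$. If it meets $\partial O$, its edges outside $I'$ are within $11L$ of $\partial O$. Otherwise it is a path of $Q$ that avoids the frame and meets the cycle at a low vertex. In both cases its edges outside $I'$ lie in $\mathcal N$. So $\mathcal N$ determines $a(e)$. $\square$

Let $V(\omega)$ be the number of vertices of a window. Let $Y(\omega)$ be the maximum of $\rho$, of $V(\omega)^{1/4}$, and of the absolute values of its labels.

**Lemma 8.** *Suppose that two necklaces have the same middle, and that their windows satisfy $Y\leq y$. Then the distances among $u$, $v$ and the vertices of the middle differ by at most $Cy$ in the two maps.*

*Proof.* We may take $y$ to be an integer. In each face, the corners of the middle form an interval whose ends have label $\rho$. Call such a corner *exposed* if its label is at least $-y-1$, and is minimal among the corners of the interval up to it, or among those from it onwards.

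Let $W$ consist of the vertices with an exposed corner, together with $u$ or $v$ if its label is at least $-y-1$. This last condition is the same in both maps. By (1), in each map the union of $W$ and the window has diameter $O(y)$.

An arc whose successor comes later in the middle is common to both maps. So is an arc from a middle corner of label at most $-y$, because neither window contains its target label. Every other arc has both ends in $W$ or in the window. Given a geodesic in one map, replace the part from its first to its last non-common edge by a path of length $O(y)$ in the other map. $\square$

## 4 Averaging along geodesics

We now prove the precise form of the theorem announced in the introduction.

**Theorem 9.** *There is a number $\theta\lesssim1$, depending only on $N$, with the following property. Let $g$ be a $C^1$ function supported in a ball of radius $O(\ell)$, with $g,\nabla g\lesssim1$. Then for $N\leq a\leq b\leq2N$,*
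$$\sum_{a\leq n<b}\zeta_n\,n^{-5/4}\;\mathbb E\Big[g(n^{-1/4}D_n)\big(A(Q_n,x_1,x_2)-\theta\,d(x_1,x_2)\big)\Big]\lesssim\frac1r .$$

The proof balances two effects. A local function depends on scale $\rho$ with probability about $1/\rho$, while resampling the window at that scale changes $g$ by about $\rho/r$. So every dyadic scale contributes the same error.

### 4.1 The law of a window and of a middle

By gambler's ruin, the paths from $0$ to their first visit to $\rho$ that stay nonnegative have total weight $1/(\rho+1)$. On $\{\max S\geq\rho\}$ we therefore have the exact factorization
$$\mathbf M=(\rho+1)^{-2}\,\mathbb P_\rho\otimes\mathbf M_\rho . \tag{15}$$
Here $\mathbb P_\rho$ is a probability measure on windows. Its arms are independent Doob transforms of the walk by $x\mapsto x+1$, so these laws are consistent in $\rho$. The measure $\mathbf M_\rho$ is carried by middles. By (13), it has mass $3(\rho+1)$, and the middles that are not high have mass at most $3(K^2+1)$.

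From now on $\rho$ is a power of two, at most $r$. Let $\mathcal B_\rho$ be the event that $\omega_{\rho/2}$ is not good, or that an arm of $\omega_\rho$ returns to $[0,K^2]$ after reaching $\rho/2$. For $\rho\leq2K^2$ it is the whole space. Outside $\mathcal B_\rho$ the window $\omega_\rho$ is good.

**Lemma 10.** *Up to negligible terms, for all $y>0$,*
$$\mathbb P_\rho(Y>y)\lesssim\min(1,\rho^2/y^2),\qquad \mathbb P_\rho(\mathcal B_\rho,\,Y>y)\lesssim\rho^{-1}\min(1,\rho^2/y^2).$$
*Moreover, the middles with exactly $q$ vertices have $\mathbf M_\rho$-mass at most $C\rho^2q^{-5/4}$.*

*Proof.* We first bound $\mathbb P_\rho(\mathcal B_\rho)$, and may assume $\rho>2K^2$. An arm returns from $\rho/2$ to $K^2$ with probability at most $(K^2+1)/(\rho/2+1)$.

For the unconditioned walk, $\mathbb E[S_{i+1}^2\mid S_i]=S_i^2+\frac23$. So $S_i^2\prod_{j<i}(1-S_j^{-2})$ is a supermartingale while the walk is positive. Start it from $K^2+1$. By Lemma 6, it reaches $\rho/2$ before $K^2$, with no barrier on a given side, with probability at most $4(K^2+1)^2/\rho^2$. Now decompose an arm at its last visit to $K^2$. The earlier part has total weight at most $G(0,K^2)=3$, and the normalizing factor is $\rho/2+1$. Thus $\mathbb P_\rho(\mathcal B_\rho)\lesssim1/\rho$.

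Outside a negligible event, the arms have length at most $\rho^2\ell$. By (2), symmetry, and the bound $\mathbb E\min(|T|,y^4)\leq Cy^2$, the conditional probability of $\{Y>y\}$ given such arms is $\tilde O(\rho^2/y^2)$ for $y\geq2\rho$. This stays true if we also require some specified trees not to be barriers. Indeed, the trees remain independent, and their laws have density at most $2$. The event $\mathcal B_\rho$ is the union of an event on the arms and of four events of this type. The first two bounds follow.

By reflection, the walks of the middle with $m$ vertices have weight at most $C\rho^2m^{-3/2}$. By the hitting time formula for simple random walk, $2m$ free trees have $q-m$ edges in total with probability at most $Cmq^{-3/2}e^{-cm^2/q}$. Summing the product over $m$ gives the last bound. $\square$

### 4.2 Proof of Theorem 9

For a necklace with $|Q|=n$, put
$$H=\mathbf 1_{a\leq n<b}\;\frac{N^{9/4}}{n^{1/4}(n+2)^2}\;\bar g(Q,u,v),$$
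where $\bar g$ is the mean of $g(n^{-1/4}D)$ when $x_1=u$, $x_2=v$ and the other points are uniform in $Q$. Then $H\lesssim1$.

Let $\omega,\omega'$ be windows at scale $\rho$, and let $y=\max(Y(\omega),Y(\omega'))$. We claim that
$$(\rho+1)^{-2}\int|H(\omega,\xi)-H(\omega',\xi)|\,\mathbf M_\rho(d\xi)\lesssim
\begin{cases}y/r^2&\text{if }y\leq r/2,\\ 1/\rho&\text{otherwise.}\end{cases} \tag{16}$$
The second case uses only the total mass. In the first case, only middles with between $N/2$ and $2N$ vertices contribute. By Lemma 10 their mass is $O(\rho^2/r)$.

The two indicators differ for at most $2y^4$ sizes of the middle. These contribute $\tilde O(y^4N^{-5/4})\lesssim y/r^2$. When the indicators agree, we couple the other points so that they coincide and lie in the middle, except with probability $O(y^4/N)$. Lemma 8 then bounds the difference by $\tilde O(y/r+y^4/N)\lesssim y/r$. This proves (16).

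Let $\Phi\lesssim1$ be local. Let $\Phi_\rho(\omega_\rho)$ be its value when the middle is reduced to a single vertex, and put $\kappa_\rho=\mathbb E_\rho\Phi_\rho$. Let $\rho_*$ be the power of two in $(r/2,r]$, and write $\kappa=\kappa_{\rho_*}$. We show that
$$\mathbf M[(\Phi-\kappa)H]\lesssim r^{-2}. \tag{17}$$

Set $\Phi_{1/2}=\kappa_{1/2}=0$ and $\delta_\rho=\Phi_\rho-\Phi_{\rho/2}$. By locality, $\delta_\rho$ vanishes outside $\mathcal B_\rho$. In particular $\kappa_\rho-\kappa\lesssim1/\rho$. Let $\hat\rho$ be the largest power of two not exceeding $\min(\max S,\rho_*)$, with $\hat\rho=1/2$ if $\max S=0$. Then
$$\Phi-\kappa=\sum_{1\leq\rho\leq\hat\rho}(\delta_\rho-\mathbb E_\rho\delta_\rho)+(\Phi-\Phi_{\hat\rho})+(\kappa_{\hat\rho}-\kappa). \tag{18}$$

By (15), the term of index $\rho$ contributes
$$(\rho+1)^{-2}\,\mathbb E\Big[\delta_\rho(\omega)\int\big(H(\omega,\xi)-H(\omega',\xi)\big)\mathbf M_\rho(d\xi)\Big],$$
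where $\omega$ and $\omega'$ are independent with law $\mathbb P_\rho$. By (16) and Lemma 10, this is
$$\lesssim\frac1{r^2}\int_0^r\frac1\rho\min\Big(1,\frac{\rho^2}{y^2}\Big)dy+\frac1\rho\cdot\frac1\rho\cdot\frac{\rho^2}{r^2}\lesssim r^{-2}.$$

Consider the last two terms of (18) on $\{\hat\rho=\rho\}$, a set of mass $O(1/\rho)$. The last term is $\tilde O(1/\rho)$. The other vanishes unless the window is in $\mathcal B_\rho$ or the middle is not high, and this has mass $\tilde O(\rho^{-2})$ by (15). So both have integral $\tilde O(\rho^{-2})$, which is enough when $\rho=\rho_*$.

When $\rho<\rho_*$, the walk stays below $2\rho$. Outside a set of negligible mass, its length is then at most $\rho^2\ell$. As in Lemma 10, condition on the walk and on the absence of specified barriers. The event $\{|Q|\geq N\}$ has conditional probability $\tilde O(\rho^2/r^2)$, and $H$ vanishes outside it. We again get $\tilde O(r^{-2})$. There are $O(\log N)$ scales, so (17) follows.

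By Lemma 7, we may apply (17) to
$$\Phi^0=\frac1{\min(\#\Gamma_s,L^3)}\qquad\text{and}\qquad\Phi^1=\frac{A_s}{\#\Gamma_s}\ \text{ truncated to }[-L^{11},L^{11}].$$
The corresponding constants satisfy $\kappa^0\geq L^{-3}$ and $|\kappa^1|\leq L^{11}$, and they depend only on $N$. With $\theta=\kappa^1/\kappa^0$, formulas (12) and (17) give
$$\sum_{a\leq n<b}\zeta_nn^{-5/4}\,\mathbb E\Big[g(n^{-1/4}D_n)\sum_z(\Phi^1-\theta\Phi^0)\Big]=4r\,\mathbf M[(\Phi^1-\theta\Phi^0)H]\lesssim\frac1r .$$

On the event of Lemma 5 the truncations are inactive. There $\sum_z\Phi^0=d(x_1,x_2)+O(1)$ and $\sum_z\Phi^1=A+\tilde O(1)$. The last error comes from $s=0$ and from $d(x_1,x_2)\leq s\leq d(x_1,x_2)+7L$. These errors contribute $\tilde O(1/r)$. Off that event all quantities are bounded by a power of $N$, so its complement contributes a negligible amount. $\square$

## 5 The scale equation

We now combine the averaging theorem with the Gauss–Bonnet formula.

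### 5.1 From curvature to dilations

**Proposition 11.** *There are numbers $\alpha,\beta\lesssim1$, depending only on $N$, such that for every $k$, every test function $f$ and all $N\leq a\leq b\leq2N$,*
$$2\sum_{a\leq n<b}\frac{\zeta_n}n\mu_n(f)=\alpha\big(\zeta_a\mu_a(f)-\zeta_b\mu_b(f)\big)+\beta\sum_{a\leq n<b}\frac{\zeta_n}n\mu_n(\dot f)+\tilde O(1/r). \tag{19}$$

*Proof.* Let $\psi=\mathbf 1_{[a,b)}$ and $H(Q)=\psi(|Q|)F(Q)$. This function does not depend on the root. In every quadrangulation with $n$ faces, the average of $\phi$ over the oriented edges is $2/n$. So the left side of (19) equals $N^{5/2}\sum_Q12^{-|Q|}\phi(Q)H(Q)$. By (8), and since $\pi(\phi)$ is negligible, it equals
$$\big\langle\phi(I)\big(H(I\cup O)-H(I'\cup O)\big)\big\rangle+\tilde O(N^{-1/2}). \tag{20}$$

Write $m=|O|$ and $j=|I|$. We have $\sum_m|\psi(m+j)-\psi(m)|\leq2\min(j,N)$. By (11) and Lemma 3, we may therefore replace $H(I\cup O)$ by
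$$\big(\psi(m+j)-\psi(m)\big)F_*(O)+\psi(m)F(I\cup O), \tag{21}$$
at a total cost $\tilde O(1/r)$. The same holds for $I'$.

To expand $F(I\cup O)$, let $F_*^{(i)}(O)$ be $F_*(O)$ with the point $x_i$ placed at the root vertex of $O$. Put $B(O)=\sum_i(F_*^{(i)}(O)-F_*(O))$, and let $\dot F_*$ be $F_*$ computed with $\dot f$. The map $I\cup O$ has $j+c_O$ vertices outside $O^\circ$, where $c_O=O(\ell)$ depends only on $O$. Each is within $\ell+\operatorname{depth}I$ of the root vertex of $O$.

We expand to first order in the probability that a point falls outside $O^\circ$, and in the factor $(m+j)^{-1/4}$. This gives
$$F(I\cup O)=F_I(O)+\frac{j+c_O}mB(O)-\frac j{4m}\dot F_*(O)+\tilde O\Big(\min\Big(\frac{j^2}{N^2},\frac jN\Big)+\frac{j(1+\operatorname{depth}I)}{Nr}\Big). \tag{22}$$
By Lemma 3, the error has integral $\tilde O(1/r)$ under $\langle\cdot\rangle$. The term with $c_O$ cancels in (20). Put
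$$\alpha=\sum_{I,I'}\pi(I)\pi(I')\,\phi(I)\,(|I|-|I'|)\lesssim1 .$$
Four contributions to (20) remain.

**The change of size.** By Lemma 4, for fixed $j$ the integral over $O$ of the first term of (21) is
$$j\big(\zeta_a\mu^*_a(f)-\zeta_b\mu^*_b(f)\big)+\tilde O\big(j\min(1,jN^{-1/2})\big).$$
By the tail bound of Lemma 3, the error has mean $\tilde O(N^{-1/4})$. So this term contributes $\alpha(\zeta_a\mu_a(f)-\zeta_b\mu_b(f))+\tilde O(1/r)$.

**The change of normalization.** By Lemma 4, the term with $\dot F_*$ contributes
$$-\frac\alpha4\sum_{a\leq n<b}\frac{\zeta_n}n\mu_n(\dot f)+\tilde O(1/r).$$

**Points in the patch.** The term with $B$ contributes $\alpha\langle\psi(m)B(O)/m\rangle$. Define $B(Q)$ for a rooted quadrangulation in the same way, using $F$ and the root vertex of $Q$. As in (11), $B(I\cup O)=B(O)+\tilde O(1/r+j/N)$.

Weighting by $1+\phi$ makes the root vertex uniform. So $(1+\phi)B(Q_n)$ has mean exactly zero for each $n$. Apply (8) to $\psi(|Q|)\frac N{|Q|}(1+\phi)B(Q)$ and divide by $N$. Since $\pi(1+\phi)=1$ up to a negligible term, we get $\langle\psi(m)B(O)/m\rangle\lesssim1/r$.

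**The change of distances.** The remaining term is $\langle\phi(I)\psi(m)(F_I(O)-F_{I'}(O))\rangle$. Let $D^I$ list the distances between the $k$ points in $I\cup O$. By Taylor's formula,
$$f(m^{-1/4}D^I)-f(m^{-1/4}D^{I'})=m^{-1/4}\,\nabla f(m^{-1/4}D^I)\cdot(D^I-D^{I'})+\tilde O(r^{-2}),$$
and the remainder vanishes unless some pair of points satisfies (10).

The event (10) does not depend on $I$. So we may restrict to $|I|\leq N/4$ when bounding its mass, and lose at most a factor $2$. The root vertex of $I\cup O$ is then near-geodesic, and each rooted map arises at most once. By (3) and Lemma 5, the expected number of oriented edges with a near-geodesic origin is $\tilde O(r)$. So (10) has mass $\tilde O(r)$, and the remainder contributes $\tilde O(1/r)$.

In the linear term, consider the pair $(x_i,x_{i'})$. Replace $m$ by $m+j$ everywhere. Sample the points uniformly in $Q=I\cup O$, keeping the indicator of $\{x_i,x_{i'}\in O^\circ\}$. The cost is
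$$\lesssim r^{-1}\big\langle j/N+|\psi(m+j)-\psi(m)|\big\rangle\lesssim1/r .$$
Next add the decompositions with $m<N/2$. They have $j>N/2$, so by (4), (7) and Lemma 3 they contribute
$$\lesssim N^{5/2}N^{-3/2}\sum_{m<N/2}(m+1)^{-5/2}\,\frac{(m+1)^2}{N^2}\lesssim N^{-1/2}.$$
We now sum over all decompositions with $x_i,x_{i'}\in O^\circ$. Averaging over the $4n$ positions of the root turns the linear term into
$$\frac14\sum_{i<i'}\sum_{a\leq n<b}\zeta_nn^{-5/4}\,\mathbb E\big[\partial_{ii'}f(n^{-1/4}D_n)\,A(Q_n,x_i,x_{i'})\big].$$
By Theorem 9, this is $\frac\theta4\sum_{a\leq n<b}\frac{\zeta_n}n\mu_n(\dot f)+\tilde O(1/r)$.

Adding the four contributions gives (19), with $\beta=(\theta-\alpha)/4$. $\square$

### 5.2 Proof of Theorem 1

The numbers $\alpha$ and $\beta$ do not depend on $f$ or $k$. We can therefore find them from two test functions, taking $a=N$ and $b=2N$.

First take $f=1$. By (5), $\zeta_N-\zeta_{2N}=\frac52\sum_{N\leq n<2N}\zeta_n/n+O(1/N)$. So (19) gives
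$$\alpha=\tfrac45+\tilde O(1/r).$$

Next take $k=3$ and $f(D)=(D_{12}-D_{13})^2$, so that $\dot f=2f$. In Schaeffer's tree pointed at $x_1$, the difference $d(x_1,x_2)-d(x_1,x_3)$ is a difference of labels. Given the tree, its mean square is $\frac23$ times the tree distance between $x_2$ and $x_3$.

Count the pairs of vertices separated by the root edge, and use invariance under re-rooting. The sum of distances over all unordered pairs, in all plane trees with $n$ edges, is then
$$n\sum_{i+j=n-1}\binom{2i}i\binom{2j}j=n4^{n-1}.$$
This gives $\mu_n(f)=\sqrt\pi/3+O(1/n)$. Comparing (19) for this $f$ with (19) for the constant function, we get $\beta\lesssim1/r$.

Now let $f$ be any test function, and put $e_n=\mu_n(f)-\mu_N(f)$. Apply (19) to $f-\mu_N(f)$ with $a=N$. For $N\leq b\leq2N$ we obtain
$$|e_b|\leq\frac CN\sum_{N\leq n<b}|e_n|+\tilde O(1/r).$$
By Grönwall's lemma,
$$\max_{N\leq n\leq2N}|\mu_n(f)-\mu_N(f)|\leq CN^{-1/4}(\log N)^C .$$
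Summing over $N,2N,4N,\dots$ shows that $\mu_n(f)$ converges at the stated rate. By [LG, M2] and (3), the limit is $\mu_\infty(f)$. $\square$

### 5.3 Proof of Proposition 2

Give each face a weight $g$. Put $\varepsilon=\sqrt{1-12g}$ and $R=2/(1+\varepsilon)$, and let $x=g+O(g^2)$ solve $x+1+x^{-1}=1/(gR^2)$. By [BDG] and [BG, Section 1.2], quadrangulations with two marked vertices at distance $i\geq1$, counted with symmetry factors, have generating function $\log(R_i/R_{i-1})$. Here $R_0=1$ and
$$R_i=R\,\frac{(1-x^i)(1-x^{i+3})}{(1-x^{i+1})(1-x^{i+2})},\qquad i\geq1 .$$
The sums telescope:
$$\sum_{i\geq1}\log\frac{R_i}{R_{i-1}}=\log R,\qquad\sum_{i\geq1}(i+1)\log\frac{R_i}{R_{i-1}}=2\log R+\log(1+x+x^2)=\log\frac xg .$$
Hence $\mathbb E[d(x_1,x_2)+1\mid x_1\neq x_2]=[g^n]\log(x/g)\,\big/\,[g^n]\log R$.

Near the dominant singularity $g=1/12$,
$$\log x=-2\operatorname{arcsinh}\sqrt{\frac{3\varepsilon}{2(1-\varepsilon)}}=-\sqrt{6\varepsilon}+O(\varepsilon^{3/2}).$$
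By singularity analysis, the two coefficients are $12^n\frac{\sqrt6}{4\Gamma(3/4)}n^{-5/4}$ and $12^n\frac1{2\sqrt\pi}n^{-3/2}$, each with relative error $O(n^{-1/2})$. Since $\mathbb P(x_1=x_2)=1/(n+2)$, the proposition follows. $\square$
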